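\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\ud{\mathrm{d}}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\A{\mathcal{A}}
\def\W{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title[The parabolic fractional $p$-Laplace equation]{Gradient regularity for the parabolic fractional $p$-Laplace equation and its sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $p\in]1,\infty[$ and $\theta\in]0,1[$ for which the evolution governed by the fractional $p$-Laplace operator of order $\theta$ produces H\"older continuous gradients. If $\theta p>p-2$, and so in particular whenever $p\le 2$, then the spatial gradient of every locally bounded weak solution is locally H\"older continuous in space and time. This is the nonlocal counterpart of the theorem of DiBenedetto and Friedman. If $\theta p\le p-2$, then the conclusion fails, even for bounded solutions of the homogeneous equation in the whole space. In that range the supremum of the spatial H\"older exponents shared by all solutions is $\theta p/(p-2)$. The results are local, and they apply to the semigroups associated with Dirichlet, Neumann and Robin exterior conditions and with the regional operator.
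\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the interior regularity of solutions of the nonlinear, nonlocal equation
\begin{equation}\label{eq.main}
\partial_t\hat u(t,x)+\mathrm{P.V.}\int_{\hat\Omega}\frac{|\hat u(t,x)-\hat u(t,y)|^{p-2}(\hat u(t,x)-\hat u(t,y))}{|x-y|^{N+\theta p}}\;\ud y=f(t,x),\qquad (t,x)\in I\times\Omega .
\end{equation}
Here, $p\in]1,\infty[$, $\theta\in]0,1[$, $I$ is an open interval, $\Omega\subseteq\hat\Omega\subseteq\R^N$ are open sets, and $f$ is locally bounded and locally Lipschitz continuous in $x$. The operator is the fractional $p$-Laplace operator if $\hat\Omega=\R^N$, and its regional version if $\hat\Omega=\Omega$. Apart from an integral bound, nothing is prescribed on $\hat\Omega\setminus\Omega$.

Well-posedness of \eqref{eq.main} follows from the theory of subgradients; see Maz\'on, Rossi \& Toledo \cite{MRT} and V\'azquez \cite{Va}. Chill \& Warma \cite{CW} have placed the equation in a general framework which covers Dirichlet, Neumann and Robin exterior conditions. They obtain comparison principles, domination and $L^q-L^\infty$ estimates, and they name precise regularity among the subjects in which the nonlocal theory lags behind the local one. For the local equation $\partial_tu=\Delta_pu$, the central regularity result is the theorem of DiBenedetto \& Friedman \cite{DF} on the H\"older continuity of the spatial gradient; see also Imbert, Jin \& Silvestre \cite{IJS}.

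For stationary solutions of \eqref{eq.main}, H\"older continuity is due to Di Castro, Kuusi \& Palatucci \cite{DKP}, explicit exponents to Brasco, Lindgren \& Schikorra \cite{BLSc}, and Lipschitz estimates to Biswas \& Topp \cite{BT}. Giovagnoli, Jesus \& Silvestre \cite{GJS} proved that fractional $p$-harmonic functions are of class $C^{1,\alpha}$ if $2\le p<2/(1-\theta)$. Li \& Zhang \cite{LZ} have built on this to treat measure data.

For time dependent solutions, H\"older continuity was proved by Liao \cite{Li} and Adimurthi, Prasad \& Tewary \cite{APT}. Explicit exponents are contained in Brasco, Lindgren \& Str\"omqvist \cite{BLSt} for $p\ge2$ and in Garain, Lindgren \& Tavakoli \cite{GLT} for $p<2$. Recently, Jesus, Sobral \& Urbano \cite{JSU} obtained Lipschitz estimates in the degenerate case. Gradient estimates for nonlinearities of linear growth are due to Diening, Kim, Lee \& Nowak \cite{DKLN}. To our knowledge, the continuity of the gradient of solutions of \eqref{eq.main} has remained open for every $p\ne2$.

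We settle the question of H\"older continuity of the gradient for all $p$ and $\theta$. The answer depends on the sign of
\begin{equation}\label{eq.sigma}
\sigma:=\theta p-p+2 ,
\end{equation}
which is the order of the operator linearized at a nonconstant affine function.
\begin{itemize}
\item If $\sigma>0$, then the spatial gradient of every locally bounded weak solution of \eqref{eq.main} is locally H\"older continuous in $(t,x)$ (Theorem \ref{thm.main}). This includes the whole singular range $1<p<2$.
\item If $\sigma\le0$, then there is a bounded solution with $f=0$ which is not of class $C^{1,\alpha}$ in space, for any $\alpha>0$ and at any time (Theorem \ref{thm.sharp}). All solutions are H\"older continuous in space with every exponent below $\theta p/(p-2)$ (Theorem \ref{thm.lip}), and this number is optimal.
\end{itemize}

The proof for $\sigma>0$ rests on an alternative, as in \cite{DF,IJS}: in a smaller cylinder, either the size of the gradient decreases, or the gradient is close to a nonzero vector. From the stationary theory in \cite{GJS} we take the plan of treating the first case by a De Giorgi argument for the degenerate linearized kernel, and the second case by the two-point method of Ishii \& Lions \cite{IL}. For nonlocal versions of that method, see Barles, Chasseigne \& Imbert \cite{BCI} and \cite{BT,JSU}.

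Three difficulties have to be overcome. First, the linearized kernel contains the factor $|u(x)-u(y)|^{p-2}$. For $p<2$ it has no useful upper bound, so that derivatives of $u$ cannot be localized by cut-off functions. We compare $u$ instead with its composition with a time dependent deformation of space, and the resulting errors involve only positive powers of $|u(x)-u(y)|$ (Lemma \ref{lem.energy}). Second, the information which makes the gradient decrease is available only on some measurable set of times. We let the deformation grow precisely at those times. Third, for $\sigma\le1$ the contribution of distant points does not remain bounded under the natural rescaling. We retain only a one-sided bound for its increments, which is stable (Lemma \ref{lem.scaling}).

The article has the following structure. Section \ref{sec.weak} contains the notion of solution and the reduction to a ball. In Section \ref{sec.lip} we prove a two-point estimate, which yields H\"older and Lipschitz bounds. Section \ref{sec.dg} provides a De Giorgi lemma and an estimate for linear equations. The main theorem is proved in Section \ref{sec.grad}, and the counterexamples are constructed in Section \ref{sec.sharp}. In Section \ref{sec.ex} we apply the results to the semigroups of \cite{CW}.

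\section{Weak solutions and their localization}\label{sec.weak}

A constant is called \emph{universal} if it depends only on $N$, $p$ and $\theta$. Balls $B_r$ are centred at the origin, $\nabla$ is the spatial gradient, and $Q:=[-1,0]\times\bar B_1$. We write
\[
J(a):=|a|^{p-2}a,\qquad k(z):=|z|^{-N-\theta p},\qquad Du(x,y):=u(x)-u(y),\qquad q:=\min\{1,p-1\},
\]
and we often suppress the time variable. We use the elementary inequalities
\begin{align}
c(|a|+|b|)^{p-2}\le\frac{J(a)-J(b)}{a-b}&\le C(|a|+|b|)^{p-2} &&(a\ne b),\label{eq.J1}\\
cX^{-1}(a-b)^p\le J(a)-J(b)&\le CX^{p-1-q}(a-b)^q &&(-X\le b\le a\le X).\label{eq.J2}
\end{align}
If $\phi\in C^2(B_r(x))$, $|\nabla\phi(x)|=G>0$, $|\nabla^2\phi|\le H$ and $Hr\le G$, then
\begin{equation}\label{eq.pv}
\Big|\int_{\rho<|z|<r}J(\phi(x)-\phi(x+z))k(z)\;\ud z\Big|\le CG^{p-2}Hr^{p-\theta p}\qquad(0<\rho<r).
\end{equation}
To see this, subtract the odd function $J(-\nabla\phi(x)\cdot z)$ and apply \eqref{eq.J1}. For $p<2$, use that $n\mapsto|n\cdot e|^{p-2}$ is integrable on the unit sphere when $|e|=1$.

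For an open set $U$ we let
\[
\E_U(u,\psi):=\frac12\int_U\int_UJ(Du)\,D\psi\;k(x-y)\;\ud y\,\ud x ,
\]
and $\A_Uu$ denotes the distribution $\psi\mapsto\E_U(u,\psi)$. We always assume that $f$, $\nabla f\in L^\infty_{loc}(I\times\Omega)$. A measurable function $\hat u:I\times\hat\Omega\to\R$ is a (locally bounded) \emph{weak solution} of \eqref{eq.main} if its restriction $u$ to $I\times\Omega$ satisfies
\[
u\in C(I;L^2_{loc}(\Omega))\cap L^p_{loc}(I;W^\theta_{p,loc}(\Omega))\cap L^\infty_{loc}(I\times\Omega),
\]
if the \emph{tail} $t\mapsto\int_{\hat\Omega}|\hat u(t,y)|^{p-1}(1+|y|)^{-N-\theta p}\,\ud y$ belongs to $L^\infty_{loc}(I)$, and if $\partial_tu+\A_{\hat\Omega}\hat u=f$ in the sense of distributions in $I\times\Omega$.

Consider an estimate on a compact subset of $I\times\Omega$, and fix a compact neighbourhood $I'\times\Omega'\subseteq I\times\Omega$ of this subset. By the \emph{local data} we mean $N$, $p$, $\theta$, these two sets, and upper bounds for $|u|$, $|f|$, $|\nabla f|$ on $I'\times\Omega'$ and for the tail on $I'$.

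The following is the only regularity theorem that we quote.

\begin{theorem}[{Liao \cite[Theorem 1.1]{Li}}]\label{thm.liao}
Let $p\in]1,\infty[$, $\hat\Omega=\R^N$ and $f=0$. Replace $k(x-y)$ in \eqref{eq.main} by a measurable kernel $K(t,x,y)=K(t,y,x)$ with $C_0^{-1}k(x-y)\le K(t,x,y)\le C_0k(x-y)$. Then every bounded weak solution is locally H\"older continuous in $I\times\Omega$. The exponent depends only on $N,p,\theta,C_0$. The H\"older norm on a compact set depends in addition only on this set, on $I\times\Omega$ and on a bound for $\|\hat u\|_\infty$.
\end{theorem}

For $\Lambda\ge0$, let $\W(\Lambda)$ be the set of all $u\in C(Q)\cap L^p(-1,0;W_p^\theta(B_1))$ such that
\begin{equation}\label{eq.local}
\partial_tu+\A_{B_1}u+g=0\quad\text{in }]-1,0[\times B_{1/2}
\end{equation}
for some bounded, measurable function $g$ satisfying
\begin{equation}\label{eq.g}
g(t,y)-g(t,x)\le\Lambda\Big(|x-y|+\big((u(t,y)-u(t,x))^+\big)^q\Big)\qquad(t\in]-1,0[,\ x,y\in B_{1/2}).
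\end{equation}
Below we test equations with positive parts of expressions containing the solution. As usual, this is justified by taking Steklov averages in time. Since the solutions are continuous, the resulting identities hold between any two times.

\begin{lemma}\label{lem.local}
Let $\hat u$ be a weak solution of \eqref{eq.main}. Then $u$ is locally H\"older continuous with a universal exponent. If $[t_0-r^{\theta p},t_0]\times\bar B_r(x_0)\subseteq I\times\Omega$, then $(t,x)\mapsto u(t_0+r^{\theta p}t,x_0+rx)$ belongs to $\W(\Lambda)$. The H\"older norms and $\Lambda$ depend only on the local data and on $r$.
\end{lemma}

\begin{proof}
After translating and rescaling, \eqref{eq.local} holds with the bounded function
\[
g(x)=\int_{\hat\Omega\setminus B_1}J(u(x)-\hat u(z))k(x-z)\;\ud z-f(x).
\]
Let $x,y\in B_{1/2}$, $|z|\ge1$ and $X\ge\sup_{B_{1/2}}|u-\hat u(z)|$. By \eqref{eq.J2} and the monotonicity of $J$,
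\begin{multline}\label{eq.split}
J(u(y)-\hat u(z))k(y-z)-J(u(x)-\hat u(z))k(x-z)\\
\le C\Big(X^{p-1-q}\big((u(y)-u(x))^+\big)^q+X^{p-1}\frac{|x-y|}{|z|}\Big)k(z).
\end{multline}
Taking $X=1+\sup_{B_1}|u|+|\hat u(z)|$ and integrating, we obtain \eqref{eq.g}.

To prove continuity, we absorb $g$ into the kernel. Let $E_\pm:=\{|z|\ge1,\ \pm z_1>0\}$, and extend $u|_{B_1}$ by the values $\pm H$ on $E_\pm$. For $x\in B_{1/2}$ put $P_\pm:=J(u(t,x)\mp H)\int_{E_\pm}k(x-z)\,\ud z$. If $H$ is large in terms of the bounds for $u$ and $g$, then $(g-P_+)/P_-$ lies between two positive universal constants. Multiply $k(x-z)$ by this quotient on $B_{1/2}\times E_-$, and symmetrically on $E_-\times B_{1/2}$. The extended function solves the homogeneous equation with the new kernel in $]-1,0[\times B_{1/2}$, and Theorem \ref{thm.liao} applies.
\end{proof}

For the rest of this section let $\sigma>0$. Then $\sigma<2$, and
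\[
\sigma_0:=\sigma-1+q=\theta p-(p-1-q)=\min\{\sigma,\theta p\}>0 .
\]
We write $Q_r:=[-r^\sigma,0]\times\bar B_r$ and
\[
u_{\lambda,\mu}(t,x):=\frac{u(\mu^{2-p}\lambda^\sigma t,\lambda x)}{\mu\lambda}.
\]

\begin{lemma}\label{lem.scaling}
There is a universal $C_*\ge1$ with the following property. Let $\lambda\in]0,1]$ and $\mu\ge\frac12$ satisfy $\mu^{2-p}\lambda^\sigma\le1$. If $u\in\W(\Lambda)$ and $|\nabla u|\le2\mu$ in $Q$, then $u_{\lambda,\mu}\in\W(C_*(1+\lambda^{\sigma_0}\Lambda))$.
\end{lemma}

\begin{proof}
The function $\tilde u=u_{\lambda,\mu}$ satisfies \eqref{eq.local} with
\[
\tilde g(t,x)=\mu^{1-p}\lambda^{\sigma-1}g(\mu^{2-p}\lambda^\sigma t,\lambda x)+\int_{B_{1/\lambda}\setminus B_1}J(\tilde u(x)-\tilde u(z))k(x-z)\;\ud z .
\]
The first term satisfies \eqref{eq.g} with the constant $2^p\lambda^{\sigma_0}\Lambda$. For the second term we use \eqref{eq.split} with $X=4|z|$, together with the integrability of $|z|^{-N-\sigma_0}$ and $|z|^{-N-\sigma}$ at infinity.
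\end{proof}

We put $\Lambda_*:=2C_*$ and $\lambda_*:=\Lambda_*^{-1/\sigma_0}$, and we define the class of \emph{normalized solutions}
\[
\cN:=\{u\in\W(\Lambda_*)\ :\ |\nabla u|\le1\text{ in }Q\}.
\]
By Lemma \ref{lem.scaling}, $u_{\lambda,1}\in\cN$ whenever $u\in\cN$ and $\lambda\le\lambda_*$.

\section{H\"older and Lipschitz estimates in space}\label{sec.lip}

In this section the sign of $\sigma$ is arbitrary.

\begin{theorem}\label{thm.lip}
Let $\beta\in]0,1]$ satisfy $\beta(p-2)<\theta p$, and let $\hat u$ be a weak solution of \eqref{eq.main}. Then
\[
|u(t,x)-u(t,y)|\le C|x-y|^\beta
\]
on every compact subset of $I\times\Omega$, where $C$ depends only on $\beta$ and the local data. In particular, $u$ is locally Lipschitz continuous in space if $\sigma>0$.
\end{theorem}

In the degenerate case the Lipschitz bound goes back to \cite{JSU}. We need a version which covers $p<2$ and which also applies to the difference between $u$ and an affine function. It is obtained in two lemmas. The first is a maximum principle for weak solutions, proved by doubling the space variable in the manner of Kru\v zkov \cite{Kr}. We let
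\[
\A^\rho u(t,x):=\int_{B_1\setminus B_\rho(x)}J(u(t,x)-u(t,z))k(x-z)\;\ud z .
\]

\begin{lemma}\label{lem.max}
Let $u\in\W(\Lambda)$, and let $\Phi$ be continuous on $[-1,0]\times\bar B_{1/3}\times\bar B_{1/3}$. Let $Z$ be the set of points at which $u(t,x)-u(t,y)-\Phi(t,x,y)$ attains its maximum. Assume that $Z\subseteq]-1,0]\times B_{1/3}\times B_{1/3}$, that $\Phi$ is smooth near $Z$, and that neither $\nabla_x\Phi$ nor $\nabla_y\Phi$ vanishes at a point of $Z$. Then the functions
\[
H_\rho:=\partial_t\Phi+\A^\rho u(t,x)-\A^\rho u(t,y)-\Lambda\big(|x-y|+|u(t,x)-u(t,y)|^q\big)
\]
satisfy $\limsup_{\rho\to0}\min_ZH_\rho\le0$.
\end{lemma}

\begin{proof}
Let $M$ be the maximum and $\zeta:=(u(t,x)-u(t,y)-\Phi-M+\eps)^+$. As $\eps\downarrow0$, the support of $\zeta$ shrinks to $Z$. We take $\eps$ and $\rho$ small and extend $\zeta$ by zero.

Fix $t$ and $y$. For $|x-x'|<\rho$, the increment of $\zeta(t,\cdot,y)$ between $x$ and $x'$ is zero or has the sign of the increment of $u-\Phi(t,\cdot,y)$. Hence $J(Du)D\zeta\ge J(D\Phi)D\zeta$ for such pairs. Together with \eqref{eq.pv} this gives
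\[
\E_{B_1}(u,\zeta(t,\cdot,y))\ge\int\big(\A^\rho u(t,x)-C\rho^{p-\theta p}\big)\zeta\;\ud x ,
\]
where $C$ is independent of $\eps$ and $\rho$. In the same way,
\[
\E_{B_1}(u,\zeta(t,x,\cdot))\le\int\big(\A^\rho u(t,y)+C\rho^{p-\theta p}\big)\zeta\;\ud y .
\]
We test \eqref{eq.local} with $\zeta$ in the variable $x$ and in the variable $y$, integrate over the remaining variable, and subtract. Since $\zeta(-1,\cdot,\cdot)=0$, condition \eqref{eq.g} yields
\[
0\le\frac12\iint\zeta(0,x,y)^2\;\ud x\,\ud y\le\int_{-1}^0\iint\big(2C\rho^{p-\theta p}-H_\rho\big)\zeta\;\ud x\,\ud y\,\ud t .
\]
Thus $H_\rho\le2C\rho^{p-\theta p}$ somewhere on the support of $\zeta$. As $H_\rho$ is continuous, we may let $\eps\downarrow0$ and then $\rho\downarrow0$.
\end{proof}

\begin{lemma}[\bf Two-point estimate]\label{lem.two}
Let $0<\beta_0\le\beta_1\le1$ and $\beta_1(p-2)<\theta p$. There is $\gamma=\gamma(N,p,\theta,\beta_0,\beta_1)>0$ such that, for all $\beta\in[\beta_0,\beta_1]$ and $\Lambda,M,L_0>0$, there is $\eps>0$ with the following property.

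Let $u\in\W(\Lambda)$ satisfy $|u(t,x)-u(t,y)|\le M|x-y|^\beta$ in $Q$. Let $L\ge L_0$ and $\xi\in\R^N$, where either $\xi=0$, or else $|\xi|=1$, $\beta=1$ and $L\le\frac12$. If
\[
\osc_{x\in B_{1/3}}\big(u(t,x)-\xi\cdot x\big)\le\eps L\qquad\text{for every }t\in[-1,0],
\]
then, with $b:=\min\{\beta+\gamma,1\}$,
\[
|u(t,x)-u(t,y)-\xi\cdot(x-y)|\le L|x-y|^b\qquad(t\in[-\tfrac12,0],\ x,y\in B_{1/8}).
\]
\end{lemma}

\begin{proof}
Put
\[
s_1:=\theta p-\beta_1(p-2)^+,\qquad\kappa:=\frac{\beta_0q}{4p},\qquad\kappa':=\kappa\min\{s_1,p-\theta p\},\qquad\gamma:=\frac{\kappa'}{4(p+N)} .
\]
Then $\kappa<\frac14$ and $2\gamma<\min\{\beta_0,s_1\}$. The exponent $d:=\beta(p-1)-\theta p$ satisfies $|d|<p$ and $\beta q-d\ge s_1>0$. In this proof constants may depend on all parameters of the statement except $L$, $\xi$ and $\eps$.

Let $\omega(r):=r^b$ if $b<1$, and $\omega(r):=r/(1+r^\gamma)$ if $b=1$. In both cases, for $r\in]0,1]$,
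\[
\tfrac12r^b\le\omega\le r^b,\qquad cr^{b-1}\le\omega'\le r^{b-1},\qquad -Cr^{b-2}\le\omega''\le-cr^{b-2+\gamma}.
\]
Choose a smooth function $\psi$ with values in $[0,1]$ which vanishes on $[-\frac12,0]\times B_{1/8}$ and equals $1$ if $t\le-\frac34$ or $|x|\ge\frac14$. Fix an integer $n\ge2/\gamma$, and let
\[
P:=(M+1)\psi^n,\qquad\Phi(t,x,y):=\xi\cdot(x-y)+L\omega(|x-y|)+P(t,x).
\]
It suffices to show that $u(t,x)-u(t,y)\le\Phi$ on $[-1,0]\times\bar B_{1/3}\times\bar B_{1/3}$. Suppose that the difference has a positive maximum. Let $(t,x,y)$ be any maximum point, $h:=x-y$ and $r:=|h|$.

\medskip
{\bf Step 1: the maximum point.} We have
\[
L\omega(r)+P(t,x)<\min\{\eps L,(M+1)r^\beta\}.
\]
Therefore $r>0$, and $r$ is as small as we wish if $\eps$ is small. Moreover $\psi(t,x)<r^{\beta/n}<1$, so that $t>-\frac34$ and $|x|<\frac14$. On $B_{r^{1-\kappa}}(x)$ we have $\psi(t,\cdot)\le Cr^{\beta/n}$, and hence
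\begin{equation}\label{eq.P}
|\partial_tP|+|\nabla P|+|\nabla^2P|\le Cr^{\beta-\gamma}.
\end{equation}
The number $G:=Lr^{b-1}$ satisfies $L_0\le G\le Cr^{\beta-1}$. In both cases allowed for $\xi$, the quantities $|\nabla_x\Phi|$ and $|\nabla_y\Phi|$ are comparable to $G$ at $(t,x,y)$. The second spatial derivatives of $\Phi$ are bounded by $CG/r$ when one of $x$, $y$ is moved by at most $r/2$. In particular, Lemma \ref{lem.max} applies.

Let
\[
\Theta(z):=J(u(x)-u(x+z))-J(u(y)-u(y+z)).
\]
Up to an error bounded by $Cr$, the difference $\A^\rho u(x)-\A^\rho u(y)$ is the integral of $\Theta k$ over the set of those $z$ for which $|z|>\rho$ and $x+z,y+z\in B_1$. For $|z|\le r^{1-\kappa}$, maximality gives
\begin{gather}
\Theta(z)\ge J(a_1)+J(a_2),\quad\text{where }a_1:=\Phi(x,y)-\Phi(x+z,y),\quad a_2:=\Phi(x,y)-\Phi(x,y+z),\label{eq.sep}\\
u(x)-u(x+z)\ge u(y)-u(y+z)-Cr^{\beta-\gamma}|z|.\label{eq.par}
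\end{gather}

\medskip
{\bf Step 2: the positive term.} Let $|z-h/4|\le r^{1+2\gamma}$. The vector $\xi$ cancels in the sum $a_1+a_2$. By \eqref{eq.P} and the bounds for $\omega'$ and $\omega''$,
\begin{align*}
a_1+a_2&\ge L\big(2\omega(r)-\omega(|h+z|)-\omega(|h-z|)\big)-Cr^{1+\beta-\gamma}\\
&\ge L(cr^{b+\gamma}-Cr^{b+2\gamma})-Cr^{1+\beta-\gamma}\ge c'r^{\beta+2\gamma}.
\end{align*}
Since $|a_1|,|a_2|\le CGr\le Cr^\beta$, the first inequality in \eqref{eq.J2} shows that $\Theta(z)\ge cr^{\beta(p-1)+2\gamma p}$. The integral of $\Theta k$ over this ball is therefore at least
\[
cr^{d+2\gamma(p+N)}=cr^{d+\kappa'/2}.
\]

\medskip
{\bf Step 3: the other terms.} Let $\rho<r^{1+\kappa}$. By \eqref{eq.sep} and \eqref{eq.pv}, the integral over $\rho<|z|<r^{1+\kappa}$ is at least
\[
-CG^{p-1}r^{-1}r^{(1+\kappa)(p-\theta p)}\ge-Cr^{d+\kappa(p-\theta p)}.
\]
For $r^{1+\kappa}\le|z|\le r^{1-\kappa}$, the inequalities \eqref{eq.par} and \eqref{eq.J2} give $\Theta^-(z)\le C|z|^{\beta(p-1)}r^{\beta_0q/2}$. Since $|d|<p$, the integral of $\Theta^-k$ over this annulus is at most
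\[
Cr^{d-\kappa p+\beta_0q/2}=Cr^{d+\kappa p}.
\]
For $|z|>r^{1-\kappa}$, the H\"older bound and \eqref{eq.J2} give $|\Theta(z)|\le C|z|^{\beta(p-1-q)}r^{\beta q}$. The corresponding integral is at most
\[
Cr^{d+\kappa(\beta q-d)}\le Cr^{d+\kappa s_1}.
\]
Finally, $|\partial_t\Phi|$, the error $Cr$ and the last term of $H_\rho$ are bounded by $Cr^{\beta q-\gamma}\le Cr^{d+s_1/2}$.

Altogether, if $\eps$ is small, then
\[
H_\rho(t,x,y)\ge cr^{d+\kappa'/2}-C r^{d+\kappa'}\ge\frac c2r^{d+\kappa'/2}
\]
at every maximum point and for all $\rho<r^{1+\kappa}$. On the compact set of maximum points, $r$ is bounded away from zero. This contradicts Lemma \ref{lem.max}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.lip}]
Let $\beta_1$ be the exponent to be reached, and let $\beta_0\le\beta_1$ be an exponent provided by Lemma \ref{lem.local}. Suppose that the assertion holds for some $\beta\in[\beta_0,\beta_1]$. Localize around an arbitrary point by Lemma \ref{lem.local}, and apply Lemma \ref{lem.two} with $\xi=0$, $L_0=1$ and $L=\max\{1,M/\eps\}$. This gives the assertion for $\min\{\beta+\gamma,1\}$. Since $\gamma$ does not depend on $\beta$, finitely many steps suffice.
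\end{proof}

\section{Interlude: A De Giorgi lemma with moving levels}\label{sec.dg}

In this section and the next, $\sigma\in]0,2[$. The following lemma combines three known devices: the time dependent barrier of Silvestre \cite{Si}, the interaction of positive and negative parts in Caffarelli, Chan \& Vasseur \cite{CCV}, and the approach to Sobolev inequalities through sets in Savin \& Valdinoci \cite{SV}. It assumes no upper bound for the kernel.

\begin{lemma}\label{lem.dg}
For every $C_1\ge1$ there is $\tau=\tau(N,\sigma,C_1)\in]0,1]$ with the following property. Let $R\ge1$, and let $m:[-\tau,0]\to[0,\infty[$ be nondecreasing and Lipschitz continuous. Let $K(t,x,y)\ge0$ be measurable and symmetric in $x,y\in B_R$. Let $G_j$ $(j\ge0)$ be bounded, measurable functions on $[-\tau,0]\times B_R$, and put
\[
\Sigma_j(t):=\{G_j(t,\cdot)\ge0\},\qquad Y_j(t):=\int_{B_R}G_j^+(t,x)^2\;\ud x .
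\]
Assume the following for every $j$.
\begin{enumerate}
\item[(i)] $G_j(-\tau,\cdot)\le0$. For $t>-\tau$ the set $\Sigma_j(t)$ is contained in $B_1$, it is empty if $m(t)=0$, and $G_j(t,\cdot)\ge2^{-j-3}m(t)$ on $\Sigma_{j+1}(t)$.
\item[(ii)] For all $-\tau\le t_1<t_2\le0$,
\[
Y_j(t_2)-Y_j(t_1)+\frac1{C_1}\int_{t_1}^{t_2}\!\iint K\,DG_j\,DG_j^+\le\int_{t_1}^{t_2}\Big(2m'\int G_j^++C_1m^2|\Sigma_j|\Big)\ud t .
\]
\item[(iii)] For almost every $(t,x)$ with $G_j(t,x)>0$,
\[
\int_{\{G_j(t,\cdot)\le0\}}K(t,x,y)\;\ud y\ge\frac{|\Sigma_j(t)|^{-\sigma/N}}{C_1}\quad\text{and}\quad\int K(t,x,y)G_j^-(t,y)\;\ud y\ge C_1m'(t).
\]
\end{enumerate}
Then $a_j:=\sup_{-\tau<t\le0}|\Sigma_j(t)|\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
The product $DG_j\,DG_j^+$ is nonnegative. It equals $G_j^+(x)(G_j^+(x)+G_j^-(y))$ if $G_j(x)>0\ge G_j(y)$. By symmetry and (iii), the term containing $m'$ in (ii) is absorbed, and
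\[
Y_j(t_2)-Y_j(t_1)\le\int_{t_1}^{t_2}\big(C_1m^2a_j-C_1^{-2}a_j^{-\sigma/N}Y_j\big)\;\ud t .
\]
(If $a_j=0$ for some $j$, then there is nothing to prove.) Since $Y_j(-\tau)=0$ and $m$ is nondecreasing, it follows that
\[
Y_j(t)\le m(t)^2\min\big\{C_1\tau|B_1|,\ C_1^3a_j^{1+\sigma/N}\big\}.
\]
For the second bound, observe that the integrand is nonpositive at all times before $t$ at which $Y_j$ exceeds that bound. By (i) and Chebyshev's inequality,
\[
a_1\le4^3C_1\tau|B_1|\qquad\text{and}\qquad a_{j+1}\le4^{j+3}C_1^3a_j^{1+\sigma/N}.
\]
Hence $a_j\to0$ if $\tau$ is small enough.
\end{proof}

From now on we fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$, and we put $c_j:=\frac12-2^{-j-1}$. Given a unit vector $e$, we let
\[
\cC_a:=\{z\in\R^N\ :\ |z\cdot e|\ge a|z|\}.
\]
We also fix $a_N\in]0,\frac12]$ such that $|B_2\setminus\cC_{a_N}|\le\frac14|B_1|$.

Our first application is a linear H\"older estimate. Estimates of this kind are known, see Imbert \& Silvestre \cite{IS}; we include the short proof.

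\begin{lemma}\label{lem.linear}
Let $C_0\ge1$, and let $K(t,x,y)\ge0$ be measurable and symmetric in $x,y\in B_{3/4}$. Assume that
\begin{equation}\label{eq.K}
K(t,x,y)\ge C_0^{-1}|x-y|^{-N-\sigma}\ \text{ if }x-y\in\cC_{a_N},\qquad\int_{|y-x|>r}K(t,x,y)\;\ud y\le C_0r^{-\sigma}\ \text{ for all }r>0 .
\end{equation}
Let $w\in C([-1,0]\times\bar B_{3/4})$ be Lipschitz continuous in $x$ uniformly in $t$, with $|w|\le1$. Suppose that
\[
\partial_tw+\mathrm{P.V.}\int_{B_{3/4}}K\,Dw\;\ud y=f\quad\text{weakly in }]-1,0[\times B_{1/4},
\]
where $|f|\le F$ and $F\ge1$. Then there are $C$, $\alpha_1>0$, depending only on $N,\sigma,C_0$, such that on $[-\frac12,0]\times\bar B_{1/8}$
\[
|w(t,x)-w(t',x')|\le C\Big(F^{1/\sigma}\big(|x-x'|+|t-t'|^{1/\sigma}\big)\Big)^{\alpha_1}.
\]
\end{lemma}

\begin{proof}
Call $w$ \emph{admissible} if it satisfies the hypotheses with $B_{3/4}$, $B_{1/4}$ and $F$ replaced by $B_1$, $B_{1/2}$ and $32C_0$. The conditions \eqref{eq.K} are invariant under the scaling $(t,x)\mapsto(\lambda^\sigma t,\lambda x)$. After such a scaling, the part of the integral over $|y|\ge1$ is bounded by $8C_0$ on $B_{1/2}$. Hence rescaling by $\lambda=cF^{-1/\sigma}$, with $c$ small, around any point of $[-\frac12,0]\times\bar B_{1/8}$ produces an admissible function.

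We claim that there are $\mu\in[\frac12,1[$ and $\lambda>0$ with $\lambda^\sigma\le\frac14$ such that $\osc_{Q_\lambda}w\le2\mu$ for every admissible $w$. Given the claim, $\mu^{-1}w(\lambda^\sigma t,\lambda x)$ is again admissible after subtracting a constant, because $2(32C_0\lambda^\sigma+8C_0)\le32C_0$. The lemma then follows by iteration.

To prove the claim, let $R$ be large and $v(t,x):=w(R^{-\sigma}t,x/R)$, and denote the rescaled kernel again by $K$. Let $\tau$ be given by Lemma \ref{lem.dg}, for the constant $C_1=C_1(N,\sigma,C_0)$ found below. Replacing $w$ by $-w$ if necessary, we may assume that the set
\[
\mathcal T:=\big\{t\in]-\tau,-\tau/2[\ :\ |\{v(t,\cdot)\le0\}\cap B_1|\ge\tfrac12|B_1|\big\}
\]
has measure at least $\tau/4$. For $\delta\in]0,\frac12]$ put
\[
m(t):=\delta\,|\mathcal T\cap[-\tau,t]|,\qquad\ell(t):=1+32C_0R^{-\sigma}(t+\tau),\qquad G_j:=v+m(\eta-c_j)-\ell .
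\]
Condition (i) of Lemma \ref{lem.dg} is clear. To obtain (ii), test the equation with $G_j^+$. The right hand side is compensated by $\ell'$. Moreover, $Dv=DG_j-mD\eta$, so that
\[
Dv\,DG_j^+\ge\tfrac12DG_j\,DG_j^+-\tfrac12m^2|D\eta|^2\big(1_{\Sigma_j}(x)+1_{\Sigma_j}(y)\big),
\]
and $\int K|D\eta|^2\,\ud y\le C$ by \eqref{eq.K}.

The first inequality in (iii) follows by integrating over $x+(B_r\cap\cC_{a_N})$, where $r$ is chosen such that $|B_r\cap\cC_{a_N}|=2|\Sigma_j(t)|$. For $t\in\mathcal T$ and $x\in B_1$, we have $G_j\le-\frac12$ on a subset of $B_1\cap(x+\cC_{a_N})$ of measure at least $\frac14|B_1|$. This gives the second inequality in (iii) if $\delta$ is small, independently of $R$.

Lemma \ref{lem.dg} yields $v\le\ell-m/2$ on $[-\tau,0]\times B_{1/2}$. If $R$ is large, then $v\le1-\delta\tau/16$ on $[-\tau/2,0]\times B_{1/2}$, and the claim follows.
\end{proof}

\section{H\"older continuity of the gradient}\label{sec.grad}

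We come to the main result of the article.

\begin{theorem}\label{thm.main}
Let $N\ge1$, $p\in]1,\infty[$ and $\theta\in]0,1[$ satisfy $\theta p>p-2$. There is $\alpha=\alpha(N,p,\theta)\in]0,1[$ such that every weak solution of \eqref{eq.main} is continuously differentiable with respect to $x$ in $I\times\Omega$, and
\[
|\nabla u(t,x)|\le C,\qquad|\nabla u(t,x)-\nabla u(t',x')|\le C\big(|x-x'|+|t-t'|\big)^\alpha
\]
on every compact subset of $I\times\Omega$. The constant $C$ depends only on the local data.
\end{theorem}

The proof occupies the rest of this section. The first two lemmas deal with solutions that are close to a nonconstant affine function. The next three show that in all other cases the gradient decreases.

\subsection{Almost affine solutions}

\begin{lemma}\label{lem.flat}
There is a universal $\eps_0>0$ with the following property. If $u\in\cN$, $|e|=1$ and $\int_Q(1-\partial_eu)\le\eps_0$, then $|\nabla u-e|\le a_N/2$ in $[-\frac12,0]\times B_{1/8}$.
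\end{lemma}

\begin{proof}
By \eqref{eq.g}, the oscillation of $g(t,\cdot)$ is at most $2\Lambda_*$. Hence
\[
\Big|\frac{\ud}{\ud t}\int u\psi\Big|\le C\|\psi\|_{C^1}\qquad\text{for every }\psi\in C_c^1(B_{1/2})\text{ with }\int\psi=0 .
\]
Let $u_s$ be the spatial mollification of $u$ at the scale $s\le\frac1{12}$. Derivatives of the mollifier have mean zero. Therefore $\nabla u_s$ is Lipschitz continuous in $(t,x)$ on $[-1,0]\times B_{1/3}$, with a constant depending only on $N,p,\theta,s$. Since
\begin{equation}\label{eq.deficit}
|\nabla u-e|^2\le2(1-\partial_eu),
\end{equation}
the $L^2$-norm of $\nabla u_s-e$ on this set is at most $\sqrt{2\eps_0}$. If $\eps_0$ is small in terms of $s$, it follows that $|\nabla u_s-e|\le s$ there. As $|u-u_s|\le s$, the oscillation of $u(t,x)-e\cdot x$ over $B_{1/3}$ is at most $3s$ for every $t$. For small $s$ we can now apply Lemma \ref{lem.two} with $\beta_0=\beta_1=1$, $\xi=e$ and $L=L_0=a_N/2$.
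\end{proof}

We write $P_r:=[-r,0]\times B_r$. Oscillations of $\nabla u$ are understood up to null sets.

\begin{lemma}\label{lem.nondeg}
There are universal $C$, $\alpha_2>0$ with the following property. If $u\in\cN$, $|e|=1$ and $|\nabla u-e|\le a_N/2$ in $Q$, then $\osc_{P_r}\nabla u\le Cr^{\alpha_2}$ for every $r\in]0,1]$.
\end{lemma}

\begin{proof}
Let $e_i$ be a coordinate vector and $0<h\le\frac1{16}$. Put
\[
w_h:=\frac{u(\cdot,\cdot+he_i)-u}{h},\qquad u^s:=u+shw_h\quad(0\le s\le1).
\]
We subtract the equations for $u$ and its translate, and we move the integrals over the complement of $B_{3/4}$ to the right hand side. By \eqref{eq.g} and \eqref{eq.J2}, $w_h$ solves the equation of Lemma \ref{lem.linear} with
\[
K=k(x-y)\int_0^1J'(Du^s)\;\ud s\qquad\text{and}\qquad F=Ch^{q-1}.
\]

Let us check \eqref{eq.K}. We have $|\nabla u^s|\le1$ and $|\nabla u^s-e|\le a_N/2$ in $B_{3/4}$. Hence $\frac{a_N}2|x-y|\le|Du^s|\le|x-y|$ if $x-y\in\cC_{a_N}$, which gives the lower bound. For the upper bound it suffices, by a dyadic decomposition, to show that
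\[
\int_{B_{3/4}\cap B_r(x)}|u^s(x)-u^s(y)|^{p-2}\;\ud y\le Cr^{N+p-2}.
\]
This is clear for $p\ge2$. For $p<2$, integrate first along lines parallel to $e$, on which $u^s$ has derivative at least $\frac12$, and use that $p-2>-1$.

Since $F^{1/\sigma}h=Ch^{\sigma_0/\sigma}$, Lemma \ref{lem.linear} gives, with $\alpha':=\alpha_1\sigma_0/\sigma$,
\begin{equation}\label{eq.wh}
|w_h(t,x)-w_h(t',x')|\le Ch^{\alpha'}\qquad\text{if }|x-x'|+|t-t'|^{1/\sigma}\le h,
\end{equation}
for points in $[-\frac12,0]\times\bar B_{1/8}$. Now $w_{2h}(t,x)=\frac12(w_h(t,x)+w_h(t,x+he_i))$. Therefore $|w_{2h}-w_h|\le Ch^{\alpha'}$ on $[-\frac12,0]\times B_{1/16}$. Summing over dyadic fractions of $h$, we obtain $|\partial_iu-w_h|\le Ch^{\alpha'}$ there. Thus $\partial_iu$ satisfies \eqref{eq.wh} on this set for all $h\le\frac1{16}$. As $\sigma<2$, the assertion holds with $\alpha_2=\alpha'/2$.
\end{proof}

\subsection{Decay of the gradient}

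For a Lipschitz function $u$ we define the \emph{linearized kernel} by
\[
K_u(x,y):=|Du(x,y)|^{p-2}k(x-y)\quad\text{if }u(x)\ne u(y),\qquad K_u(x,y):=0\quad\text{otherwise}.
\]
It may vanish on large sets. At points where the gradient is large, however, it charges the sets which matter.

\begin{lemma}\label{lem.ray}
Let $a\in]0,1]$ and $|e|=1$. Let $u$ be $1$-Lipschitz on $B_r(x)$ and differentiable at $x$, and put $E_a:=\{\partial_eu<1-a^2/32\}$. If $x\notin E_a$, then for every measurable set $E$ with $E_a\subseteq E\subseteq B_r(x)$,
\[
\int_EK_u(x,y)\;\ud y\ge c(a,p)\,r^{-N-\sigma}|E\cap(x+\cC_a)| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq.deficit}, $|\nabla u-e|\le a/4$ at $x$ and almost everywhere outside $E$. For a unit vector $n\in\cC_a$ let
\[
\chi(s):=\sgn(n\cdot e)\big(u(x+sn)-u(x)\big),\qquad E_n:=\{s\in]0,r[\ :\ x+sn\in E\}.
\]
Then $\chi'(0)\ge3a/4$. For almost every $n$, we also have $\chi'\ge3a/4$ almost everywhere outside $E_n$. Let $]0,s_0[\ \subseteq\ ]0,r[$ be the largest interval of this form on which $\chi(s)>as/2$. On this interval $as/2\le\chi(s)\le s$, and so
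\[
I_n:=\int_{E_n}K_u(x,x+sn)s^{N-1}\;\ud s\ge cs_0^{-1-\sigma}\big|E_n\cap\,]0,s_0[\big| .
\]
If $s_0=r$, then $I_n\ge cr^{-1-\sigma}|E_n|$. If $s_0<r$, then
\[
\frac{as_0}2=\chi(s_0)\ge\frac{3as_0}4-2\big|E_n\cap\,]0,s_0[\big| ,
\]
whence $I_n\ge\frac{ca}8s_0^{-\sigma}\ge\frac{ca}8r^{-1-\sigma}|E_n|$. It remains to note that $|E_n|\ge r^{1-N}\int_{E_n}s^{N-1}\,\ud s$ and to integrate over $n$.
\end{proof}

The next lemma is the energy inequality for directional derivatives announced in the introduction. For $u\in\cN$ and $R\ge8$, we consider
\[
v(t,x):=R\,u(R^{-\sigma}t,x/R)\qquad\text{on }[-1,0]\times B_R .
\]
This function is $1$-Lipschitz in $x$ and solves $\partial_tv+\A_{B_R}v+g_R=0$ in $]-1,0[\times B_{R/2}$. By \eqref{eq.g},
\begin{equation}\label{eq.gR}
g_R(t,y)-g_R(t,x)\le\Lambda_*R^{-\sigma}|x-y|\qquad\text{whenever }v(t,x)\ge v(t,y).
\end{equation}

\begin{lemma}[\bf Energy inequality by deformation]\label{lem.energy}
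There are universal $C_1,C_2\ge1$ with the following property. Let $v$ be as above, $|e|=1$ and $\tau\in]0,1]$. Let $m:[-\tau,0]\to[0,1]$ be nondecreasing and Lipschitz continuous, with $m(-\tau)=0$. Put
\[
\phi_j(t,x):=\eta(x/R)\big(1+m(t)(\eta(x)-c_j)\big),\qquad\ell(t):=1+C_2R^{-\sigma}(t+\tau),\qquad G_j:=\phi_j\,\partial_ev-\ell .
\]
Then conditions \emph{(i)} and \emph{(ii)} of Lemma \ref{lem.dg} hold with $K(t,\cdot,\cdot)=K_{v(t,\cdot)}$.
\end{lemma}

\begin{proof}
We have $0\le\phi_j\le1+m$, and $\phi_j\le1$ outside the support of $\eta$. On $\Sigma_{j+1}(t)$ we have $\partial_ev\ge\frac12$, and $G_j-G_{j+1}=2^{-j-2}m\,\partial_ev$ on $B_1$. These facts give (i). To prove (ii), fix $j$ and write $\phi=\phi_j$.

\medskip
{\bf Step 1: the deformed solution.} For small $h>0$, the map $T=T_t:x\mapsto x+h\phi(t,x)e$ is a diffeomorphism of $B_R$, with Jacobian determinant $\Delta=1+h\partial_e\phi$. Let
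\[
V(t,x):=v(t,T_tx),\qquad w:=V-v,\qquad\zeta:=(w-h\ell)^+ .
\]
Since $w\le h\phi$, the function $\zeta$ vanishes outside the support of $\eta$, and $0\le\zeta\le mh$. So no further cut-off is needed.

For a test function $\psi$ supported in $B_2$, the chain rule and a change of variables give
\[
\langle\partial_tV,\psi\rangle=\big\langle\partial_tv,(\psi/\Delta)\circ T^{-1}\big\rangle+h\int\partial_t\phi\,(\partial_ev\circ T)\,\psi\;\ud x .
\]
This identity holds for smooth $v$ and extends to our $v$ by mollification. Changing variables in the double integral, we also obtain
\[
\E_{B_R}\big(v,(\psi/\Delta)\circ T^{-1}\big)=\E_{B_R}(V,\psi)+\mathcal R(\psi),
\]
where
\begin{gather*}
\mathcal R(\psi):=\frac12\iint J(DV)\big(\psi(x)b(x,y)-\psi(y)b(y,x)\big)k(x-y)\;\ud y\,\ud x,\\
b(x,y):=\Delta(y)\frac{k(Tx-Ty)}{k(x-y)}-1 .
\end{gather*}
Subtracting the equations for $V$ and $v$ and testing with $\zeta$ yields
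\begin{multline}\label{eq.identity}
\frac12\frac{\ud}{\ud t}\int\zeta^2+\E_{B_R}(V,\zeta)-\E_{B_R}(v,\zeta)\\
=-\mathcal R(\zeta)+\int\big(g_R-g_R\circ T+h\,\partial_t\phi\,(\partial_ev\circ T)-h\ell'\big)\zeta .
\end{multline}
Where $\zeta>0$, we have $v(Tx)>v(x)$. By \eqref{eq.gR}, the last integral is therefore at most $h(2\Lambda_*R^{-\sigma}+m'-\ell')\int\zeta$.

Put $X:=|DV|+|Dv|$, so that $X\le3|x-y|$. By \eqref{eq.J1},
\begin{equation}\label{eq.mono}
\E_{B_R}(V,\zeta)-\E_{B_R}(v,\zeta)\ge c_p\mathcal G,\qquad\mathcal G:=\iint_{\{X>0\}}X^{p-2}Dw\,D\zeta\;k(x-y)\;\ud y\,\ud x .
\end{equation}
Note that $Dw\,D\zeta\ge|D\zeta|^2$.

\medskip
{\bf Step 2: the remainder.} For $x,y\in B_2$ we have
\[
|b(x,y)|\le Cmh\qquad\text{and}\qquad|b(x,y)-b(y,x)|\le Cmh|x-y| .
\]
On $B_2\times B_2$, the integrand of $\mathcal R(\zeta)$ is thus bounded by $k(x-y)$ times
\[
CmhX^{p-1}\big(|D\zeta|+\zeta(y)|x-y|\big)\le\frac{c_p}2X^{p-2}|D\zeta|^2+Cm^2h^2|x-y|^p\big(1_{\{\zeta>0\}}(x)+1_{\{\zeta>0\}}(y)\big).
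\]
Here we used Young's inequality and $\zeta\le mh$. The function $|z|^pk(z)$ is locally integrable.

Outside $B_2\times B_2$, only pairs with one point $x\in B_1$ and the other point $y\in B_R\setminus B_2$ contribute. For these,
\[
|b(x,y)|\le\frac{Ch}{|y|}\big(m+1_{\{|y|>R/2\}}\big)\qquad\text{and}\qquad\frac{|J(DV)|\,k(x-y)}{|y|}\le C|y|^{-N-\sigma}.
\]
Their contribution is at most $Ch(m+R^{-\sigma})\int\zeta$. Using $\zeta\le mh$ once more, we arrive at
\[
|\mathcal R(\zeta)|\le\frac{c_p}2\mathcal G+Cm^2h^2|\{\zeta>0\}|+C'hR^{-\sigma}\int\zeta ,
\]
with universal constants. We choose $C_2:=C'+2\Lambda_*$. Then \eqref{eq.identity} and \eqref{eq.mono} give
\begin{equation}\label{eq.cacc}
\frac{\ud}{\ud t}\int\zeta^2+c_p\mathcal G\le2hm'\int\zeta+Cm^2h^2|\{\zeta>0\}| .
\end{equation}

\medskip
{\bf Step 3: the limit.} We integrate \eqref{eq.cacc} over $[t_1,t_2]$, divide by $h^2$ and let $h\to0$. For every $t$ and almost every $x$,
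\[
w/h\to\phi\,\partial_ev,\qquad\zeta/h\to G_j^+,\qquad\limsup_{h\to0}1_{\{\zeta>0\}}\le1_{\Sigma_j(t)},
\]
and all these functions are uniformly bounded. Also $X\to2|Dv|$. Fatou's lemma applies to $\mathcal G/h^2$, whose integrand is nonnegative. This proves (ii).
\end{proof}

\begin{lemma}[\bf The alternative]\label{lem.alt}
There are universal $\lambda_0\in]0,\lambda_*]$ and $\mu\in[\frac12,1[$ such that every $u\in\cN$ has at least one of the following properties.
\begin{enumerate}
\item[(a)] $|\nabla u|\le\mu$ in $Q_{\lambda_0}$.
\item[(b)] $|\nabla u-e|\le a_N/2$ in $Q_{\lambda_0}$ for some unit vector $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem.energy}. The constants are chosen in the order $C_1,\tau,\eps,a,\delta,R$.

\medskip
{\bf Step 1: the choice of $\tau$.} Assume that $m\le\frac1{128}$. If $G_j(t,x)>0$, then $\partial_ev(t,x)>1-m$. Hence $x\notin E_{1/2}$ and $E_{1/2}\subseteq\{G_j\le0\}$, where the sets $E_a$ refer to $v(t,\cdot)$. Choose $r$ with $|B_r\cap\cC_{1/2}|=2|\Sigma_j(t)|$. Then $r\le C(N)$, so that $B_r(x)\subseteq B_R$ if $R$ is large. Lemma \ref{lem.ray} gives
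\[
\int_{\{G_j\le0\}}K_{v}(x,y)\;\ud y\ge cr^{-N-\sigma}|\Sigma_j(t)|=c'|\Sigma_j(t)|^{-\sigma/N}.
\]
After enlarging the universal constant $C_1$, this is the first inequality in (iii) of Lemma \ref{lem.dg}. Let $\tau$ be the universal number given by that lemma.

For $\eps\in]0,\tau/2[$ and a unit vector $e$, put
\[
\mathcal T_e:=\Big\{t\in[-\tau,0]\ :\ \int_{B_1}(1-\partial_ev(t,x))\;\ud x\ge\eps\Big\}.
\]

\medskip
{\bf Step 2: the case $|\mathcal T_e|<2\eps$ for some $e$.} Let $R\ge1/\lambda_*$ and $\lambda:=\tau^{1/\sigma}/R$. Then $u_{\lambda,1}\in\cN$, and
\[
\int_Q(1-\partial_eu_{\lambda,1})\le\tau^{-1-N/\sigma}\int_{-\tau}^0\int_{B_1}(1-\partial_ev)\le\tau^{-1-N/\sigma}(1+4|B_1|)\eps .
\]
We fix $\eps$, independently of $R$, such that the right hand side is at most $\eps_0$. Lemma \ref{lem.flat} then gives (b), with $\lambda_0$ depending on $R$.

\medskip
{\bf Step 3: the case $|\mathcal T_e|\ge2\eps$ for all $e$.} Choose $a\in]0,\frac12]$ so small that $|B_1|a^2/32\le\eps/2$ and $|B_2\setminus\cC_a|\le\eps/8$. Fix $e$. For $t\in\mathcal T_e$ we have $|E_a\cap B_1|\ge\eps/4$, because $1-\partial_ev\le2$. Consequently,
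\[
|E_a\cap B_2(x)\cap(x+\cC_a)|\ge\eps/8\qquad(x\in B_1).
\]
Let $0<\delta\le a^2/64$ and $m(t):=\delta\,|\mathcal T_e\cap[-\tau,t]|$. On $E_a$ we have
\[
G_j\le(1+m)(1-a^2/32)-1\le-a^2/64 .
\]
If $t\in\mathcal T_e$ and $G_j(t,x)>0$, then $x\notin E_a$, and Lemma \ref{lem.ray} with $r=2$ yields
\[
\int K_v(x,y)G_j^-(t,y)\;\ud y\ge\frac{a^2}{64}\,c(a,p)\,2^{-N-\sigma}\,\frac\eps8 .
\]
Since $m'=\delta1_{\mathcal T_e}$, the second inequality in (iii) holds if $\delta$ is small. The choice of $\delta$ does not depend on $R$ or $e$.

By Lemmas \ref{lem.energy} and \ref{lem.dg}, $(1+m/2)\,\partial_ev\le\ell$ in $]-\tau,0]\times B_{1/2}$. For $t\ge-\eps$ we have $m(t)\ge\delta\eps$. Finally, we fix $R$ so large that the requirements of Steps 1 and 2 are met and $C_2R^{-\sigma}\le\delta\eps/4$. Then
\[
\partial_ev\le\mu:=\frac{1+\delta\eps/4}{1+\delta\eps/2}<1\qquad\text{in }[-\eps,0]\times B_{1/2}.
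\]
As $e$ is arbitrary, this gives (a) for a universal $\lambda_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.main}]
We first show that there are universal $C$, $\alpha>0$ such that
\begin{equation}\label{eq.osc}
\osc_{P_r}\nabla u\le Cr^\alpha\qquad(u\in\cN,\ 0<r\le1).
\end{equation}
Fix $\lambda\le\lambda_0$ with $\mu^{2-p}\lambda^\sigma\le\lambda_0^\sigma$, and let $\vartheta:=\min\{\lambda,\mu^{2-p}\lambda^\sigma\}<1$. Put $u_0:=u$. As long as $u_n$ has property (a) of Lemma \ref{lem.alt}, put $u_{n+1}:=(u_n)_{\lambda,\mu}$. By Lemma \ref{lem.scaling}, $u_{n+1}\in\cN$. Whenever $u_n$ is defined,
\[
\osc_{P_{r\vartheta^n}}\nabla u\le\mu^n\osc_{P_r}\nabla u_n\le2\mu^n\qquad(0<r\le1).
\]
If the construction stops at $u_n$, then $u_n$ has property (b). Lemma \ref{lem.nondeg}, applied to $(u_n)_{\lambda_0,1}$, then improves the right hand side to $C\mu^nr^{\alpha_2}$. Whether the construction stops or not, \eqref{eq.osc} holds with
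\[
\alpha:=\min\Big\{\frac12,\ \alpha_2,\ \frac{\log\mu}{\log\vartheta}\Big\}.
\]

Now let $\hat u$ be a weak solution, and let $(t_0,x_0)$ range over a compact subset of $I\times\Omega$. By Lemma \ref{lem.local} and Theorem \ref{thm.lip}, a fixed rescaling $\tilde u$ of $u$ around $(t_0,x_0)$ belongs to $\W(\Lambda)$ and satisfies $|\nabla\tilde u|\le M$. Here $\Lambda$ and $M\ge1$ depend only on the local data. By Lemma \ref{lem.scaling}, $\tilde u_{\lambda',M}\in\cN$ for some $\lambda'>0$ with the same dependence. Hence the oscillation of $\nabla u$ on $(t_0,x_0)+P_r$ is at most $Cr^\alpha$ for all small $r$.

Every small ball in $\R^{1+N}$ is contained in such a cylinder of comparable size. Thus $\nabla u$ has a representative with the asserted bounds. Since $u$ is continuous, this representative is its classical spatial gradient.
\end{proof}

\section{Persistence of singularities for $\theta p\le p-2$}\label{sec.sharp}

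We now show that the conditions on the exponents in Theorems \ref{thm.lip} and \ref{thm.main} are sharp.

\begin{theorem}\label{thm.sharp}
Let $N\ge1$ and $\theta p\le p-2$. Put $\beta_*:=\frac{\theta p}{p-2}\in]0,1]$ and $\gamma:=\frac2{p-2}$. There are $T,r_0,c>0$ and a bounded, continuous weak solution $u$ of \eqref{eq.main} with $I=]0,T[$, $\Omega=\hat\Omega=\R^N$ and $f=0$, which depends only on $t$ and $|x_1|$ and satisfies
\begin{equation}\label{eq.lower}
u(t,x)-u(t,0)\ge c|x_1|^{\beta_*}\big|\log|x_1|\big|^{-\gamma}\qquad(t\in I,\ 0<|x_1|<r_0).
\end{equation}
For no $t\in I$ and no $\alpha>0$ is $u(t,\cdot)$ of class $C^{1,\alpha}$ near the origin. If $\theta p<p-2$, then $u(t,\cdot)$ is not H\"older continuous there with any exponent $\beta>\beta_*$.
\end{theorem}

\begin{proof}
The last two assertions follow from \eqref{eq.lower}, since $u(t,\cdot)$ is even. Integrating $k$ over $z_2,\dots,z_N$ gives a constant multiple of $|z_1|^{-1-\theta p}$. After rescaling time, we may therefore assume that $N=1$. Note that $p>2$, so that $J\in C^1(\R)$. We write $\A=\A_\R$.

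We use the following consequence of Gronwall's lemma. Suppose that a bounded function $w$ satisfies
\[
\partial_tw(x)\le\int K(t,x,y)(w(y)-w(x))\;\ud y-W(t,x)w(x),
\]
where $K,W\ge0$ and where $\int K\,\ud y$ and $W$ are bounded. If $w(0,\cdot)\le0$, then $w\le0$.

\medskip
{\bf Step 1: existence.} Let $u_0$ be bounded and even, with a modulus of continuity $\omega$ such that $\int_\R\omega(|z|)^{p-1}k(z)\,\ud z<\infty$. Replace $k$ by $k_n:=\min\{k,n\}$. Then \eqref{eq.main} becomes an ordinary differential equation in $C_b(\R)$ with a locally Lipschitz continuous right hand side. Its solution $u_n$ with initial value $u_0$ is even. Comparing $u_n$ with constants and with its translates, we see that it is global, that $|u_n|\le\|u_0\|_\infty$, and that $u_n(t,\cdot)$ has the modulus $\omega$. Hence $\partial_tu_n$ is bounded uniformly in $n$.

A subsequence converges locally uniformly to a function $u$ with the same properties. By dominated convergence,
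\begin{equation}\label{eq.integral}
u(t,x)=u_0(x)-\int_0^t\A u(s,x)\;\ud s,\qquad\A u(x)=\int_\R J(u(x)-u(x+z))k(z)\;\ud z ,
\end{equation}
and the integrals converge absolutely. By Fubini's theorem, $u$ is a weak solution.

\medskip
{\bf Step 2: the case $\beta_*<1$.} Let $\omega(r):=r^{\beta_*}|\log r|^{-\gamma}$ for $r\le r_0$, and let $\omega$ be constant for $r\ge r_0$. For small $r_0$ this function is nondecreasing and concave. It is then a modulus of continuity of $u_0(x):=\omega(|x|)$. By the mean value theorem,
\[
|\A u(t,r)-\A u(t,0)|\le2(p-1)\omega(r)\int_\R\omega(|z|)^{p-2}k(z)\;\ud z=C\omega(r).
\]
The integral is finite, since its integrand equals $|z|^{-1}|\log|z||^{-2}$ near the origin. By \eqref{eq.integral}, $u(t,r)-u(t,0)\ge(1-Ct)\omega(r)$, which is \eqref{eq.lower}.

\medskip
{\bf Step 3: the case $\beta_*=1$, an upper bound.} Now $k(z)=|z|^{1-p}$. Let $a(r):=|\log r|^{-\gamma}$ for $r\le r_0$, and let $a$ be constant for $r\ge r_0$. For small $r_0$ we have $a\le1$ and
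\begin{equation}\label{eq.a}
a(x)\le a(y)\le a(x)\sqrt{y/x}\qquad(0<x<y).
\end{equation}
Choose $a_0\in C_c([0,\infty[)$ with $0\le a_0\le a$ and $a_0=a$ on $[0,r_0]$. We apply Step 1 to $u_0(x):=\int_0^{|x|}a_0$, with $\omega(r)=\min\{r,\|u_0\|_\infty\}$. We claim that
\begin{equation}\label{eq.upper}
|\partial_xu(t,x)|\le Ca(|x|)\qquad(0\le t\le1).
\end{equation}

For fixed $x$, the function $u_n(\cdot,x)$ solves the scalar equation $\dot U=-\int J(U-u_n(t,y))k_n(x-y)\,\ud y$. Its right hand side is continuously differentiable in $(x,U)$. Hence $v:=\partial_xu_n$ exists and is continuous. It is odd, and $|v|\le1$. Differentiating the equation and reflecting, we obtain for $x>0$
\[
\partial_tv(x)=\int_0^\infty K(x,y)(v(y)-v(x))\;\ud y-W(x)v(x),
\]
where
\[
K(x,y):=J'(Du_n)\big(k_n(x-y)-k_n(x+y)\big)\ge0,\qquad W(x):=2\int_0^\infty J'(Du_n)k_n(x+y)\;\ud y\ge0 .
\]
For $y>x$ we have $J'(Du_n)\le(p-1)(y-x)^{p-2}$ and $k_n(x-y)-k_n(x+y)\le k(x-y)-k(x+y)$. Therefore
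\[
K(x,y)\le\frac C{y-x}\min\Big\{1,\frac x{y-x}\Big\}.
\]
Together with \eqref{eq.a} this gives $\int_0^\infty K(x,y)(a(y)-a(x))\,\ud y\le C'a(x)$, with $C'$ independent of $n$. The comparison principle above, applied to $\pm v-e^{C't}a$ on $]0,\infty[$, yields $|v|\le e^{C't}a$. Letting $n\to\infty$ proves \eqref{eq.upper}.

\medskip
{\bf Step 4: the case $\beta_*=1$, the lower bound.} Let $t\le1$ and $0<r<r_0$. We write $\A u(x)=\int J(u(x)-u(y))k(x-y)\,\ud y$ for $x\in\{0,r\}$. By \eqref{eq.upper} and \eqref{eq.a}, the set $\{|y|\le2r\}$ contributes at most $Cra(r)$ to each of the two integrals. Since $u$ is even, the remaining part of $\A u(r)-\A u(0)$ equals
\begin{multline*}
\int_{|y|>2r}\big(J(u(r)-u(y))-J(u(0)-u(y))\big)k(r-y)\;\ud y\\
+\int_{2r}^\infty J(u(0)-u(y))\big(k(y-r)+k(y+r)-2k(y)\big)\;\ud y .
\end{multline*}
In absolute value this is at most
\[
Cra(r)\int_0^\infty\min\{1,ya(y)\}^{p-2}y^{1-p}\;\ud y+Cr^2\int_{2r}^\infty\frac{a(y)}{y^2}\;\ud y\le Cra(r).
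\]
By \eqref{eq.a}, $u_0(r)\ge\frac23ra(r)$. Thus \eqref{eq.integral} gives $u(t,r)-u(t,0)\ge(\frac23-Ct)ra(r)$, which is \eqref{eq.lower}.
\end{proof}

\section{Examples and Remarks}\label{sec.ex}

\begin{example}[\bf Semigroups with exterior conditions]
We take the Euclidean setting of Chill \& Warma \cite[Section 3]{CW}, with the kernel $k(x-y)$ and a symmetric, open interaction set $\mathbf S\subseteq\hat\Omega\times\hat\Omega$ containing $\Omega\times\hat\Omega$. Let $S$ be the Neumann semigroup $S^N$, or one of the semigroups $S^{B,\nu}$ of \cite[Section 6]{CW} with $B(x,\cdot)=0$ for $x\in\Omega$. This covers the Dirichlet and Robin conditions and, for $\hat\Omega=\Omega$, the regional operator.

Let $u_0\in L^2(\Omega)$ with $|u_0|\le M$, and let $u(t):=S(t)u_0$. The semigroup fixes $0$ and is $L^\infty$-contractive \cite[Sections 4 and 6]{CW}, so that $|u(t)|\le M$. For $t>0$, the elliptic extension $\hat u(t)$ is the unique extension of $u(t)$ of least energy. Truncation at $\pm M$ does not increase the energy, and hence $|\hat u(t)|\le M$.

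The energy of $\hat u(t)$ is continuous in $t>0$ (see Brezis \cite[Chapter III]{Br}). By weak compactness and uniqueness, $t\mapsto\hat u(t)$ is weakly continuous in the energy space, and so it has a jointly measurable version. Testing the subgradient inclusion with functions in $C_c^\infty(\Omega)$ shows that $\hat u$ is a weak solution of \eqref{eq.main} with $f=0$.

If $\theta p>p-2$, then Theorem \ref{thm.main} gives
\[
S(t):L^2(\Omega)\cap L^\infty(\Omega)\to C^{1,\alpha}_{loc}(\Omega)\qquad(t>0).
\]
Interpolating between this bound and the contractivity in $L^2(\Omega)$, we obtain a version for gradients of the H\"older type estimates in \cite[Section 8]{CW}, which is also valid for $p<2$. Namely, if $\Omega'\subseteq\Omega$ is compact and $u_0,v_0\in L^2(\Omega)$ are bounded by $M$, then
\[
\sup_{\Omega'}|\nabla S(t)u_0-\nabla S(t)v_0|\le C\,\|u_0-v_0\|_{L^2(\Omega)}^{\frac{\alpha}{1+\alpha+N/2}},
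\]
where $C=C(N,p,\theta,\Omega,\Omega',t,M)$.
\end{example}

\begin{remark}
Theorem \ref{thm.main} includes time independent solutions. In contrast, the singularities in Theorem \ref{thm.sharp} are inherited from the initial value, and that theorem makes no assertion about the stationary equation.
\end{remark}

\begin{remark}
We do not identify the best exponent $\alpha$ in Theorem \ref{thm.main}, and our constants are not uniform as $\theta\uparrow1$. For $\theta p\le p-2$, Theorems \ref{thm.lip} and \ref{thm.sharp} leave open whether the endpoint exponent $\theta p/(p-2)$ is attained by all solutions.
\end{remark}

\end{document}
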